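\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\CAR}{M_{2^\infty}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\spec}{\operatorname{spec}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Free hypergraph C*-algebras beyond the arithmetical hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A representation of a finite hypergraph assigns a projection to each vertex so that each edge becomes a partition of unity. Perfect quantum strategies for synchronous nonlocal games are described by such representations. Their existence is undecidable, but in the finite-dimensional, approximate and commuting operator models it lies within the first two levels of the arithmetical hierarchy.

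We determine the complexity in the hyperfinite model, which describes infinite spin chains and quantum fields. Deciding whether a hypergraph has a representation in the hyperfinite II$_1$ factor is $\Sigma^1_1$-complete. Hence so is deciding whether a finite nonlocal game can be won with certainty using infinitely many EPR pairs. The same holds for representations in the CAR algebra, the Cuntz algebra $\Ot$ and the free group factors. It follows that some game can be won in this way, but only by measurements whose approximation on finitely many qubits has no hyperarithmetical rate. Moreover, if ZFC has an $\omega$-model, then the winnability of some game is independent of ZFC together with all true sentences of arithmetic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Mermin--Peres magic square~\cite{mermin} is a finite system of equations between self-adjoint unitaries. It has no scalar solution, but it has one on two qubits, and so two players who share two EPR pairs can win the associated game. Systems of this kind can be written as hypergraphs~\cite{afls}. The \emph{free hypergraph C*-algebra} $C^*(H)$ of a finite hypergraph $H$ is the universal unital C*-algebra generated by projections $p_v$, one for each vertex, subject to
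\begin{equation}\label{edges}
	\sum_{v\in e} p_v = 1 \qquad \text{for every edge } e.
\end{equation}
A \emph{representation of $H$ in $D$} is a solution of~\eqref{edges} by projections of the C*-algebra $D$. Fritz~\cite{fritz} identified the algebras $C^*(H)$ with the C*-algebras of synchronous nonlocal games. He proved several of their properties undecidable and deduced that particular instances are independent of ZFC.

The exact complexity of the existence of a perfect strategy is now known in the usual models. It is $\Pi^0_1$-complete for commuting operators~\cite{slofstra}. It is $\Sigma^0_1$-complete in finite dimensions~\cite{mip}, and for synchronous games a tensor product of infinite-dimensional Hilbert spaces gives nothing more~\cite{kps}. It is $\Pi^0_2$-complete for limits of finite-dimensional strategies~\cite{mny}, which correspond to representations in the ultrapower $\R^\omega$ of the hyperfinite II$_1$ factor~\cite{kps}.

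None of these models describes two players who hold infinitely many EPR pairs. The observables of each player then form the factor $\R$ itself~\cite{ksw}. Under standard assumptions, the local algebras of quantum field theory are hyperfinite as well~\cite{bdf}. It is known that $\R$ realizes correlations which matrix algebras do not~\cite{mr}, and that $\R^\omega$ contains groups which $\R$ does not~\cite{thom}. One might expect the complexity of this model to lie between those of its neighbours.

We show that it lies outside the arithmetical hierarchy. Representability in $\R$ is $\Sigma^1_1$-complete, and so is representability in the CAR algebra $\CAR$, in $\Ot$, or in a free group factor (Theorem~\ref{main} and Corollary~\ref{complete}). Thus every sentence of arithmetic, with any number of quantifiers, can be translated effectively into a finite game which is winnable with infinitely many EPR pairs exactly when the sentence is true (Corollary~\ref{games}). The number of pairs needed to approximate a winning strategy need not have a hyperarithmetical bound (Corollary~\ref{modulus}). We also obtain instances which remain independent when every true sentence of arithmetic is added to ZFC (Corollary~\ref{zfc}).

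The idea of the proof is that hyperfiniteness can force a process to stop without bounding the time at which it stops. We use property (T) to construct such a process, and we let a nondeterministic machine restart it. A representation in $\R$ then certifies that the machine restarts the process infinitely often. Section~\ref{equations} compresses the whole infinite computation into a finite hypergraph. Along the way, we find that $\Ot$ is itself a free hypergraph C*-algebra.

Several ingredients have earlier sources. Our two uses of property (T) follow Connes and Jones~\cite{cj} and Wassermann~\cite{wassermann}. Recurring computations are a standard source of $\Sigma^1_1$-hardness~\cite{harel,ah}. Encoding presentations in games goes back to Slofstra~\cite{slofstra} for groups, and Chen and Zhao~\cite{cz} encode the traces of real unitary presentations in synchronous correlations. Theorem~\ref{morita} is a version of this which retains the whole C*-algebra.

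\subsubsection*{Conventions}
C*-algebras and $*$-homomorphisms are unital, apart from ideals, and $\otimes$ is the minimal tensor product. A \emph{symmetry} is a self-adjoint unitary. A \emph{polynomial} is a noncommutative $*$-polynomial with rational coefficients. A set of integers is $\Sigma^1_1$ if it is defined by an existential quantifier over $\N^\N$ followed by an arithmetical formula. Hardness refers to computable many-one reductions.

\subsubsection*{Caveat}
Our results concern exact representations and winning probability exactly one. They have no counterpart with a gap in the winning probability, since the supremum over hyperfinite strategies equals the supremum over finite-dimensional ones.

\section{Free hypergraph C*-algebras and polynomial equations}
\label{equations}

\subsection{Permanence properties}

Call a projection in $C^*(H)$ \emph{named} if it is one of the $p_v$, and call a symmetry $s$ named if $(1+s)/2$ is named. We say that an element \emph{can be named} if it becomes named after adding vertices and edges in a way that leaves the algebra unchanged. The first lemma is essentially from~\cite{fritz}.

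\begin{lem}\label{boolean}
For named projections $p$ and $q$, each of the relations $p=q$, $pq=0$ and $pq=qp$ can be imposed by adding vertices and edges. Sums of orthogonal named projections can be named, and so can Boolean combinations of commuting named projections.
\end{lem}

\begin{proof}
The letter $r$ stands for new vertices. The edge $\{r\}$ names $1$, and $\{p,r\}$ names $1-p$. Using the latter twice gives a second name for $p$, so we may assume that $p$ and $q$ are distinct vertices. The edges $\{p,r\}$ and $\{r,q\}$ impose $p=q$. The edge $\{p,q,r\}$ imposes $pq=0$ and names $1-p-q$. The edges
\[
	\{r_{00},r_{01},r_{10},r_{11}\},\qquad \{p,r_{00},r_{01}\},\qquad \{q,r_{00},r_{10}\}
\]
impose $pq=qp$ and name $r_{11}=pq$. In each case the new projections are determined by the old ones. Hence the algebra is unchanged if the relation already holds.
\end{proof}

Let $F_m$ be the universal C*-algebra generated by symmetries $b_1,\ldots,b_m$. Write $X_i,Z_i\in M_{2^k}$ for the Pauli matrices on the $i$th qubit.

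\begin{lem}\label{pauli}
For $k\ge2$, the algebra $M_{2^k}\otimes F_m$ is a free hypergraph C*-algebra in which all $X_i$, $Z_i$ and $b_j$ are named.
\end{lem}

\begin{proof}
Disjoint edges of size two give free symmetries $X_i,Z_i,b_j$. Make all pairs of them commute, except for the pairs $(X_i,Z_i)$ and $(b_j,b_l)$. For each $i\ge2$, use Lemma~\ref{boolean} to impose the magic square relations
\[
	[X_1X_i,Z_1Z_i]=0,\qquad [X_1Z_i,Z_1X_i]=0,\qquad (X_1X_i)(Z_1Z_i)=-(X_1Z_i)(Z_1X_i).
\]
The third says that $X_iZ_i=-Z_iX_i$. The first then says that $X_1Z_1=-Z_1X_1$. Conversely, these anticommutation relations imply all three. This is the standard presentation of $M_{2^k}\otimes F_m$.
\end{proof}

\begin{lem}\label{conjugate}
Let $X$ and $Z$ be anticommuting named symmetries. If $b$ and $s$ are named symmetries which commute with both of them, then $sbs$ can be named.
\end{lem}

\begin{proof}
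Adjoin a new symmetry $c$ and make it commute with $X$ and $Z$. Put $E_\pm=(1\pm Z)/2$. By Lemma~\ref{boolean}, we can name the symmetries $d=bE_++cE_-$ and $sX$, and make them commute. Since
\[
	(sX)\,d\,(sX)=sbs\,E_-+scs\,E_+,
\]
this relation holds if $c=sbs$. Conversely, it implies $cE_-=sbs\,E_-$, and conjugating by $X$ gives $cE_+=sbs\,E_+$. Thus the added relations say exactly that $c=sbs$.
\end{proof}

\subsection{Hypergraph C*-algebras via finite presentations}

\begin{thm}\label{morita}
Let $B$ be the universal C*-algebra generated by finitely many partial isometries subject to finitely many polynomial equations. Then one can compute $k$ and a hypergraph $H$ with $C^*(H)\cong M_{2^k}(B)$.
\end{thm}

\begin{proof}
Suppose first that the generators are symmetries $b_1,\ldots,b_m$. Clear the denominators in each equation, multiply it by $2$, and pad it with copies of $1-1$. Each equation then has the form
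\[
	w_1+\cdots+w_N=0,
\]
where the $w_i$ are words in $-1,b_1,\ldots,b_m$, and $N=2^l\ge2$ is the same for all equations. Take $k=l+1$ in Lemma~\ref{pauli}. On the first $l$ qubits, name the diagonal matrix units $E_1,\ldots,E_N$ and the projection $P=\prod_{i\le l}(1+X_i)/2$, all of whose entries are $1/N$.

The unitary $W=\sum_iE_iw_i$ is a product of symmetries $1-E_i+E_ib$ with $b\in\{-1,b_1,\ldots,b_m\}$, and these can be named. They commute with the last qubit, as does $P$. So $WPW^*$ can be named by repeated use of Lemma~\ref{conjugate}. It is orthogonal to $P$ if and only if
\[
	0=PWP=\tfrac1N(w_1+\cdots+w_N)P.
\]
Imposing this orthogonality for every equation turns $M_{2^k}\otimes F_m$ into $M_{2^k}(B)$.

For the general case, associate to a contraction $x$ the $4\times4$ symmetry
\begin{equation}\label{dilation}
	\beta(x)=\begin{pmatrix} y&(1-y^2)^{1/2}\\ (1-y^2)^{1/2}&-y\end{pmatrix},
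	\qquad y=\begin{pmatrix}0&x^*\\x&0\end{pmatrix}.
\end{equation}
Its $(2,1)$ entry is $x$. If $x$ is a partial isometry, then $(1-y^2)^{1/2}=1-y^2$, so $\beta(x)$ is polynomial in $x$. Now take as generators the Pauli matrices on two qubits and one symmetry $b_j$ for each generator of $B$. The entries of $b_j$, regarded as elements of the commutant of $M_4$, are polynomials in these generators. Let $x_j$ be the $(2,1)$ entry. The equations $x_jx_j^*x_j=x_j$ and $b_j=\beta(x_j)$, together with those of $B$, present $M_4(B)$. The first case applies to this presentation.
\end{proof}

\begin{ex}\label{cuntz}
The maximal C*-algebra of any finitely presented group is Morita equivalent to a free hypergraph C*-algebra, and so is the graph C*-algebra of any finite graph. Since $M_{2^k}(\Ot)\cong\Ot$, there is a hypergraph $K$ with $C^*(K)\cong\Ot$. This algebra is nonzero and has no trace. Thom asked in~\cite{fritz} whether that can happen, and Paddock and Slofstra~\cite{ps} first showed that it can.
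\end{ex}

A \emph{system} is a finite set of polynomial equations. A \emph{solution} of it in $D$ is a tuple of contractions in $D$ which satisfies them.

\begin{cor}\label{systems}
From a system one can compute a hypergraph $H$ and $k\in\N$ with the following properties. If $H$ has a representation in $D$, then the system has a solution in $D$. If the system has a solution in $D$, then $H$ has a representation in $M_{2^k}(D)$.
\end{cor}

\begin{proof}
As above, let $B$ be generated by $M_4$ and symmetries $b_j$. This time require only that their $(2,1)$ entries satisfy the system. A homomorphism $B\to D$ gives a solution in $D$. A solution in $D$ gives a homomorphism $B\to M_4(D)$ by~\eqref{dilation}. Apply Theorem~\ref{morita} to $B$, which embeds unitally in each of its matrix algebras.
\end{proof}

\subsection{Hypergraph C*-algebras via recurrences}

\begin{defn}
A \emph{recurrence} in a finite tuple of variables $x$ consists of finitely many \emph{initial equations} $f(x)=0$ and finitely many \emph{step equations} $g(x,x')=0$, all polynomial. A \emph{solution} in $D$ is a sequence $x^{(0)},x^{(1)},\ldots$ of tuples of contractions with $f(x^{(0)})=0$ and $g(x^{(n)},x^{(n+1)})=0$ for all $f$, $g$ and $n$. A \emph{partial solution of length $N$} is a finite sequence $x^{(0)},\ldots,x^{(N)}$ satisfying these conditions for $n<N$.
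\end{defn}

We store the $n$th term of a solution in a corner of trace $2^{-n-1}$, damped by a factor $2^{-n}$. Finitely many operators then hold the whole sequence.

\begin{thm}\label{recurrences}
From a recurrence one can compute a hypergraph $H$ such that, for every C*-algebra $D$:
\begin{enumerate}
\item if $H$ has a representation in $D$, then the recurrence has a solution in $D$;
\item if the recurrence has a solution in $D$, then $H$ has a representation in $D\otimes\CAR$.
\end{enumerate}
\end{thm}

\begin{proof}
For each variable $x_j$, add a variable $y_j$ and the step equation $x_j^*x_j+y_j^*y_j=1$. This does not affect solvability, and it makes the norm bounds a consequence of the equations. We continue to write $x$ for the enlarged tuple. By Corollary~\ref{systems} and $M_{2^k}\otimes\CAR\cong\CAR$, it suffices to find a system with the two properties required of $H$.

The variables of the system are $h,e,v,s_0,s_1$ and a tuple $T$ of the same length as $x$. Its first equations are, for $a,b\in\{0,1\}$,
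\begin{gather*}
	h=h^*,\qquad e=e^2=v^*v,\qquad vv^*=1-e,\qquad he=e,\qquad hT_j=T_jh,\\
	hs_a=2s_ah,\qquad s_a^*s_b=4\delta_{ab}\,h^2(1-e),\qquad s_0s_0^*+s_1s_1^*=h^2.
\end{gather*}
Put $T'=2(s_0Ts_0^*+s_1Ts_1^*)$, which also commutes with $h$. For each initial equation, add $e\,f(T)=0$. For each step equation, write $g=g_0+\cdots+g_d$ with $d\ge1$ and $g_i$ homogeneous of degree $i$, and add
\begin{equation}\label{homog}
	\sum_{i=0}^d h^{3(d-i)}\,g_i(h^2T,T')=0.
\end{equation}

(1) Take a solution of the system in $D$. For every continuous real function $\phi$ we have $\phi(h)s_a=s_a\phi(2h)$. Let $\lambda\ne0$ lie in $\spec(h(1-e))$. Then $2\lambda\in\spec(h)$. Otherwise we could choose $\phi$ vanishing on $\spec(h)$ with $\phi(2\lambda)=1$, and obtain the contradiction
\[
	0=\phi(2h)s_0^*s_0\phi(2h)=4\phi(2h)^2h^2(1-e).
\]
Since $h=e+h(1-e)$ is a contraction, repeated doubling of $\lambda$ must reach $1$, and $\lambda$ itself cannot be $1$. Hence $\spec(h)\subseteq\{0\}\cup\{2^{-n}:n\ge0\}$. The spectral projections $e_n$ of $h$ at $2^{-n}$ belong to $D$, and they satisfy $e_0=e$ and $e_ns_a=s_ae_{n+1}$.

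The elements $s_{a,n}=2^ne_ns_a$ satisfy
\begin{equation}\label{halving}
	s_{a,n}^*s_{b,n}=\delta_{ab}\,e_{n+1},\qquad s_{0,n}s_{0,n}^*+s_{1,n}s_{1,n}^*=e_n.
\end{equation}
So $\theta_n(z)=\sum_as_{a,n}zs_{a,n}^*$ is a unital homomorphism $e_{n+1}De_{n+1}\to e_nDe_n$. Likewise, $\theta(z)=z+vzv^*$ is a unital homomorphism $e_0De_0\to D$. Put $\xi^{(n)}=2^nTe_n$. Then
\[
	h^3e_n=8^{-n}e_n,\qquad h^2Te_n=8^{-n}\xi^{(n)},\qquad T'e_n=8^{-n}\theta_n(\xi^{(n+1)}).
\]
Multiplying~\eqref{homog} by $e_n$ therefore gives $g(\xi^{(n)},\theta_n(\xi^{(n+1)}))=0$ in $e_nDe_n$. Also $f(\xi^{(0)})=0$ in $e_0De_0$. Hence $x^{(n)}=\theta\theta_0\cdots\theta_{n-1}(\xi^{(n)})$ solves the recurrence in $D$.

(2) Choose orthogonal projections $e_n\in\CAR$ of trace $2^{-n-1}$. Projections of equal trace in $\CAR$ are equivalent. So there are partial isometries $s_{a,n}$ satisfying~\eqref{halving}, and there is $v$ with $v^*v=e_0$ and $vv^*=1-e_0$. Given a solution $(x^{(n)})$ in $D$, put $e=e_0$ and
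\[
	h=\sum_n2^{-n}e_n,\qquad s_a=\sum_n2^{-n}s_{a,n},\qquad T=\sum_n2^{-n}x^{(n)}\otimes e_n.
\]
These series converge in norm to contractions in $D\otimes\CAR$. They satisfy the first equations and $e\,f(T)=0$. The left side of~\eqref{homog} is $\sum_n8^{-nd}g(x^{(n)},x^{(n+1)})\otimes e_n=0$.
\end{proof}

\section{$\Sigma^1_1$-complete properties and independence of true arithmetic}

Recall that $D$ is \emph{exact} if $D\otimes-$ preserves short exact sequences. Nuclear algebras such as $\CAR$ and $\Ot$ are exact. Exactness passes to subalgebras and, by a theorem of Kirchberg, to quotients~\cite{bo}.

A \emph{Haagerup algebra} will mean a von Neumann algebra $M$ with a faithful normal tracial state $\tau$, whose identity map is a pointwise $\|\cdot\|_2$-limit of trace-preserving unital completely positive maps that are compact on $L^2(M)$. Examples are $\R$ and the free group factors $L(\mathbb F_n)$~\cite{bo}.

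\subsection{A recurrence that has to stop}

Let $\Gamma=SL_3(\Z)$, and let $\gamma$ be the elementary matrix acting by $(i,j,k)\mapsto(i+j,j,k)$. We use the following standard facts.
\begin{itemize}
\item The group $\Gamma$ is finitely presented. For $m\ne0$, the normal closure of $\gamma^m$ has finite index~\cite{mennicke}.
\item The group $\Gamma$ has property (T)~\cite{bhv,bo}. Thus positive definite functions on $\Gamma$ that converge pointwise to $1$ converge uniformly. Moreover, $C^*(\Gamma)$ contains a \emph{Kazhdan projection}, which acts in every unitary representation as the projection onto the invariant vectors.
\end{itemize}

\begin{prop}\label{stop}
There is a recurrence $\mathcal G$ with the following properties.
\begin{enumerate}
\item It has partial solutions of every length in $\CAR$.
\item It has no solution in any nonzero corner $zMz$ of a Haagerup algebra.
\item It has no solution in any nonzero exact C*-algebra.
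\end{enumerate}
\end{prop}

\begin{proof}
Fix a finite presentation of $\Gamma$ whose first generator is $\gamma$. The variables are $u_i$, one for each generator, together with $a,p,t,r,f$ and $v_1,\ldots,v_4,w_1,\ldots,w_{16}$. The initial equations say that the $u_i$ are unitaries satisfying the relations of $\Gamma$, and that
\[
	a=u_1,\qquad p=p^*=p^2,\qquad \sum_iv_ipv_i^*=1,\qquad \sum_iw_ifw_i^*=1.
\]
The step equations are
\begin{gather}
	u_i'=u_i,\qquad p'=p,\qquad a'=a^2,\label{carry}\\
	t^*t=tt^*=p,\qquad ta=-at,\label{anti}\\
	r=r^*=r^2,\qquad ru_i=u_ir,\qquad a^2r=r,\qquad rf=f,\qquad af=-f,\label{finite}\\
	f=\textstyle\sum_iw_i'f'(w_i')^*.\label{nonzero}
\end{gather}

(1) Let $N\ge1$, and let $\rho_m$ be the permutation representation of $\Gamma$ on $(\Z/2^m)^3$. Choose orthogonal projections $E,E_0,\ldots,E_N\in\CAR$ with $\tau(E)=1/2$ and $\tau(E_n)=2^{-n-2}$. Each of their corners contains a unital copy of every $M_{8^m}$. Define the $u_i$ by $\rho_N$ on $E$, by $\rho_{n+1}$ on $E_n$, and trivially on the remainder. Put $a^{(n)}=u_1^{2^n}$.

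Let $p\le E$ be the projection onto the points with odd second coordinate. It has trace $1/4$, so suitable $v_i$ exist. On these points, all cycles of $\gamma$ have length $2^N$. For $n<N$, the cycles of $\gamma^{2^n}$ therefore have even length. Alternating signs along them define $t^{(n)}$ satisfying~\eqref{anti}.

Put $r^{(n)}=E_n$. The element $\gamma^{2^n}$ acts on $(\Z/2^{n+1})^3$ as an involution that moves half of the points. Let $f^{(n)}\le E_n$ be its eigenprojection for $-1$. Then~\eqref{finite} holds. Since $\tau(f^{(n)})=2^{-n-4}$, we can choose partial isometries $w_i^{(n)}$, some of them zero, which satisfy~\eqref{nonzero} and the last initial equation.

For (2) and (3), consider a solution in a nonzero C*-algebra. It defines a unitary representation $\pi$ of $\Gamma$, with $a^{(n)}=\pi(\gamma)^{2^n}$ by~\eqref{carry}. The initial equations and~\eqref{nonzero} show that $p$ and all $f^{(n)}$ are nonzero.

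(2) Extend $\pi$ to a representation in $M$ which is trivial on $1-z$. A nonzero integer $m$ is an odd multiple of some $2^n$, and then $t=t^{(n)}$ anticommutes with $\pi(\gamma)^m$. Hence
\[
	\tau\big(p\,\pi(\gamma)^m\big)=\tau\big(t\,\pi(\gamma)^mt^*\big)=-\tau\big(\pi(\gamma)^mp\big),
\]
so this number is zero. The vectors $p\,\pi(\gamma)^m$, $m\in\Z$, are thus pairwise orthogonal and have the same nonzero length. It follows that $\pi(\Gamma)$ is not totally bounded in $L^2(M)$.

On the other hand, let $\phi_\alpha$ be the maps in the definition of a Haagerup algebra. The functions $g\mapsto\tau\big(\phi_\alpha(\pi(g))\pi(g)^*\big)$ are positive definite and converge pointwise to $1$, hence uniformly. For every unitary $u$,
\[
	\|\phi_\alpha(u)-u\|_2^2\le2-2\operatorname{Re}\tau\big(\phi_\alpha(u)u^*\big).
\]
So $\phi_\alpha$ converges to the identity uniformly on $\pi(\Gamma)$. Each $\phi_\alpha(\pi(\Gamma))$ is totally bounded, and therefore so is $\pi(\Gamma)$. This is a contradiction.

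(3) Suppose that the solution lies in $D\subseteq\mathcal B(\mathcal H)$. By~\eqref{finite}, the subspace $r^{(n)}\mathcal H$ is $\Gamma$-invariant. On it, $\gamma^{2^{n+1}}$ acts trivially and $\gamma^{2^n}$ does not. The action there factors through a finite group. So $\pi$ has a finite-dimensional irreducible subrepresentation $\sigma_n$ in which $\gamma$ has order exactly $2^{n+1}$. The $\sigma_n$ are pairwise inequivalent.

Let $L$ be the product of the matrix algebras in which the conjugates $\bar\sigma_n$ act. Let $J\subseteq L$ be the ideal of sequences tending to zero, and put $\bar\sigma=(\bar\sigma_n)_n$. Let $P\in D\otimes L$ be the image of the Kazhdan projection under $\pi\otimes\bar\sigma$. Every coordinate of $P$ is a nonzero projection, so $P\notin D\otimes J$.

We claim that $P$ vanishes in $D\otimes(L/J)$, which shows that $D$ is not exact. Represent $L/J$ faithfully on a Hilbert space, and let $\bar\sigma_\infty$ be the resulting representation of $\Gamma$. If the claim fails, then $\pi\otimes\bar\sigma_\infty$ has a nonzero invariant vector. Regard it as a Hilbert--Schmidt intertwiner and pass to an eigenspace of its absolute value. This gives a finite-dimensional irreducible $\rho$ such that $\rho\otimes\bar\sigma_\infty$ has a nonzero invariant vector. But $\rho\otimes\bar\sigma_n$ has one for at most one $n$. So the image of the Kazhdan projection under $\rho\otimes\bar\sigma$ lies in $M_{\dim\rho}\otimes J$, and its image under $\rho\otimes\bar\sigma_\infty$ is zero. This is a contradiction.
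\end{proof}

\subsection{Representations in a given algebra}

A \emph{counter machine} has finitely many states, one of them initial, finitely many counters, and transitions numbered $1,\ldots,\ell$. Transition $j$ leads from one state to another. It may require some counters to be zero, and it then adds $\delta_i(j)\in\{-1,0,1\}$ to counter $i$. Some transitions are \emph{marked}.

A \emph{run} is an infinite sequence of consecutive transitions which starts in the initial state with all counters zero, meets all zero tests, and keeps the counters nonnegative. It is \emph{recurring} if it uses marked transitions infinitely often. The existence of a recurring run is $\Sigma^1_1$-hard; see Appendix~\ref{logic}.

\begin{thm}\label{main}
From a counter machine one can compute a hypergraph $H$ with the following properties.
\begin{enumerate}
\item If the machine has a recurring run, then $H$ has a representation in $\CAR$.
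\item Otherwise, $H$ has no representation in a nonzero exact C*-algebra, and none in a Haagerup algebra.
\item In either case, $H$ has a representation in $\R^\omega$.
\end{enumerate}
\end{thm}

\begin{proof}
Add a new state with an unmarked loop, and an unmarked transition to it from the initial state. Neither transition involves the counters. This does not affect recurring runs, and it provides a run without marked transitions.

We construct a recurrence and let $H$ be the hypergraph that Theorem~\ref{recurrences} assigns to it. Its variables are $q_1,\ldots,q_\ell$, one variable $c_i$ for each counter, two variables $b$ and $\hat b$, and the tuple $y$ of variables of $\mathcal G$. Write $m$ for the sum of the $q_j$ over the marked transitions. There are three groups of equations.

\emph{The machine.} The initial equations are $c_i=1$, and $q_j=0$ for each $j$ that does not start in the initial state. The step equations are
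\[
	q_j=q_j^*=q_j^2,\qquad \sum_jq_j=1,\qquad c_i'=\sum_j2^{-\delta_i(j)}q_jc_i.
\]
We also require $q_jq_k'=0$ unless $k$ starts where $j$ ends, and $q_j(1-c_i)=0$ if $j$ tests counter $i$ for zero.

\emph{Centrality.} The initial equation is $\hat b=b$. The step equations are
\[
	b=b^*,\qquad (3\ell+1)\,b=b'+3\sum_jj\,q_j,\qquad b'q_j=q_jb',\qquad \hat b'=\hat b,
\]
together with the equations saying that $\hat b$ commutes with every unprimed variable.

\emph{Restarts.} For each initial equation $f$ of $\mathcal G$, take the initial equation $f(y)=0$ and the step equation $m\,f(y')=0$. For each step equation $g$ of $\mathcal G$, take the step equation $(1-m)\,g(y,y')=0$.

A run $(j_n)$ gives a scalar solution of the first two groups. Let $q_j^{(n)}$ be $1$ if $j=j_n$ and $0$ otherwise. Let $c_i^{(n)}=2^{-k}$, where $k$ is the value of counter $i$ before step $n$. Finally put
\[
	b^{(n)}=\sum_{k\ge n}3j_k\,(3\ell+1)^{n-k-1}\in[0,1],\qquad \hat b^{(n)}=b^{(0)}.
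\]
Call $n$ a \emph{restart} of the run if $n=0$ or $j_{n-1}$ is marked. The third group now asks for a partial solution of $\mathcal G$ beginning at each restart and ending just before the next. If there is a last restart, it asks for a full solution from there on.

(1) A recurring run has no last restart. Proposition~\ref{stop}(1) therefore gives a solution in $\CAR$. So $H$ has a representation in $\CAR\otimes\CAR\cong\CAR$.

(3) Use the run without marked transitions. The ultraproduct of partial solutions of increasing length is a solution of $\mathcal G$ in $\R^\omega$. So $H$ has a representation in $\R^\omega\otimes\CAR$, which maps to $(\R\mathbin{\bar\otimes}\R)^\omega\cong\R^\omega$.

(2) Suppose that there is no recurring run, and that $H$ has a representation in $D\ne0$. Let $A\subseteq D$ be the C*-algebra generated by a solution of the recurrence.

On the range of $q_j^{(n)}$, the element $(3\ell+1)b^{(n)}$ has spectrum in $[3j-1,3j+1]$. These intervals are disjoint, so the $q_j^{(n)}$ lie in $C^*(1,b^{(n)})$. Hence so does $b^{(n+1)}$. By induction, all of them lie in $C^*(1,b^{(0)})$. Since $b^{(0)}=\hat b^{(n)}$ for every $n$, this algebra is central in $A$.

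Let $Q$ be the central subalgebra generated by the $q_j^{(n)}$. It contains all $c_i^{(n)}$. A character $\chi$ of $Q$ selects one transition at each time. By the first group of equations, these transitions form a run; the counters are nonnegative because $|\chi(c_i^{(n)})|\le1$. This run has a last restart $n(\chi)$.

Suppose that $D$ is exact. Fix $\chi$, extend it to a state of $A$, and pass to the GNS representation. The image of $A$ is nonzero and exact, and $Q$ acts there through $\chi$. The images of the $y^{(n)}$ with $n\ge n(\chi)$ solve $\mathcal G$. This contradicts Proposition~\ref{stop}(3).

Suppose that $D$ is a Haagerup algebra. The spectrum of $Q$ is the union of the countably many closed sets $\{\chi:n(\chi)=n_0\}$. One of them has a nonzero spectral projection $z\in Q''\subseteq D$, which commutes with $A$. The $zy^{(n)}$ with $n\ge n_0$ solve $\mathcal G$ in $zDz$. This contradicts Proposition~\ref{stop}(2).
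\end{proof}

\begin{cor}\label{complete}
Let $D$ be one of $\R$, $L(\mathbb F_n)$ with $n\ge2$, $\CAR$ and $\Ot$. Then the set of hypergraphs having a representation in $D$ is $\Sigma^1_1$-complete.
\end{cor}

\begin{proof}
Each of these algebras contains $\CAR$ unitally, and each is exact or a Haagerup algebra. So the set is $\Sigma^1_1$-hard by Theorem~\ref{main}.

For the upper bound, consider the $*$-algebra over $\mathbb Q[i]$ generated by the standard generators of $D$. The canonical faithful state is computable on it. The operator norm is a limit of roots of moments of this state, so rational bounds on it are arithmetical conditions. A representation of $H$ is specified by a sequence of tuples of contractions in this $*$-algebra, whose $k$th term is within $2^{-k}$ of all later terms and satisfies the relations of $C^*(H)$ up to $2^{-k}$. Distances are measured by $\|\cdot\|_2$ for the two kinds of factors and by the operator norm otherwise. The existence of such a sequence is a $\Sigma^1_1$ statement.
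\end{proof}

Together with Example~\ref{cuntz}, this also settles the homomorphism problem.

\begin{cor}
There is a fixed hypergraph $K$ such that the existence of a homomorphism $C^*(H)\to C^*(K)$ is a $\Sigma^1_1$-complete property of $H$.
\end{cor}

\subsection{Games with infinitely many EPR pairs}

The \emph{game of $H$} is played as follows. The players receive edges $e$ and $f$ and answer with vertices $v\in e$ and $w\in f$. They lose if $v\ne w$ and at least one of $v,w$ lies in $e\cap f$. This game is synchronous.

A \emph{hyperfinite strategy} consists of an injective von Neumann algebra $\mathcal A\subseteq\mathcal B(\mathcal H)$ of any type, a unit vector $\psi\in\mathcal H$, and partitions of unity $(P_{e,v})_{v\in e}$ in $\mathcal A$ and $(Q_{f,w})_{w\in f}$ in $\mathcal A'$. It is \emph{perfect} if $P_{e,v}Q_{f,w}\psi=0$ for every losing combination. Infinitely many EPR pairs are the special case $\mathcal A=\R$, $\mathcal H=L^2(\R)$ and $\psi=1$.

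\begin{cor}\label{games}
The following conditions on a hypergraph $H$ are equivalent, and they are $\Sigma^1_1$-complete.
\begin{enumerate}
\item $H$ has a representation in $\R$.
\item The game of $H$ has a perfect strategy using infinitely many EPR pairs.
\item The game of $H$ has a perfect hyperfinite strategy.
\end{enumerate}
They remain $\Sigma^1_1$-hard under the promise that finite-dimensional strategies win with probability arbitrarily close to one.
\end{cor}

\begin{proof}
Given (1), left and right multiplication by the $p_v$ on $L^2(\R)$ give (2). Clearly (2) implies (3).

Assume (3). For $v\in e\cap f$, the losing conditions give $P_{e,v}\psi=P_{e,v}Q_{f,v}\psi=Q_{f,v}\psi$. Let $\varphi$ be the vector state of $\psi$ on $\mathcal A$, and let $s$ be its support. Since $Q_{e,v}\in\mathcal A'$, we have $\varphi(P_{e,v}a)=\varphi(aP_{e,v})$ for all $a\in\mathcal A$. Thus $P_{e,v}$ commutes with $s$. Also $(P_{e,v}-P_{f,v})\psi=0$, so $p_v=sP_{e,v}$ does not depend on $e$.

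The $p_v$ form a representation of $H$. They generate a von Neumann subalgebra $N$ of the centralizer of $\varphi$ in $s\mathcal As$, so $\varphi$ is a faithful trace on $N$. By Takesaki's theorem there is a conditional expectation from $s\mathcal As$ onto $N$. Hence $N$ is injective. A finite injective algebra with separable predual embeds in $\R$ by Connes' theorem~\cite{connes}. This gives (1).

Completeness is Corollary~\ref{complete}. The last assertion follows from Theorem~\ref{main}(3), since a representation in $\R^\omega$ gives finite-dimensional strategies with winning probability tending to one~\cite{kps}.
\end{proof}

Let $\mathbb E_n:\R\to M_{2^n}$ be the trace-preserving expectation onto the first $n$ qubits. Call $F:\N\to\N$ a \emph{modulus} for a representation in $\R$ if
\[
	\|p_v-\mathbb E_{F(k)}(p_v)\|_2\le2^{-k}\qquad\text{for all $v$ and $k$}.
\]
Thus $F(k)$ EPR pairs suffice to approximate the measurements to accuracy $2^{-k}$. Every representation has a modulus, and any larger function is a modulus too.

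\begin{cor}\label{modulus}
There is a hypergraph which has a representation in $\R$, but has none with a hyperarithmetical modulus.
\end{cor}

\begin{proof}
Fix $H$ and $F$. Consider the following statement: for every $j$, there are positive contractions in some $M_{2^n}(\mathbb Q[i])$ which satisfy the relations of $C^*(H)$ and the first $j$ modulus inequalities, up to $2^{-j}$ in $\|\cdot\|_2$. This statement is arithmetical in $F$. It holds if $H$ has a representation with modulus $F$. Conversely, a sequence of witnesses is totally bounded in $L^2(\R)$, and any limit point is such a representation.

If the corollary were false, then representability in $\R$ would be defined by an existential quantifier over hyperarithmetical $F$ followed by an arithmetical formula. By Kleene's theorem on restricted quantification~\cite{sacks}, it would be $\Pi^1_1$. No $\Sigma^1_1$-complete set is $\Pi^1_1$.
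\end{proof}

\subsection{Independence from ZFC and true arithmetic}

Let $\mathrm{TA}$ be the set of true first-order sentences of arithmetic. The theory $\mathrm{ZFC}+\mathrm{TA}$ settles the existence of a perfect strategy for every game in the finite-dimensional, approximate and commuting operator models, since these statements are arithmetical. An \emph{$\omega$-model} is a model whose natural numbers are the standard ones.

\begin{cor}\label{zfc}
Suppose that ZFC has an $\omega$-model. Then there is a hypergraph $H$ such that $\mathrm{ZFC}+\mathrm{TA}$ neither proves nor refutes that the game of $H$ has a perfect strategy using infinitely many EPR pairs.
\end{cor}

\begin{proof}
Corollary~\ref{games} is a theorem of ZFC, so Lemma~\ref{omega} applies.
\end{proof}

\subsection{Concluding remarks}

The failure of the Connes embedding problem~\cite{mip} and of Kirchberg's embedding problem~\cite{openai} shows that $\R^\omega$ and $\Ot^\omega$ are not universal. Our results concern the other step, from these ultrapowers down to $\R$ and $\Ot$. They show that no arithmetical criterion decides when approximate representations can be replaced by exact ones.

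Our hypergraphs are large, and we obtain no information on the smallest Bell scenario in which the models differ. The construction also uses additive relations, so it does not apply to groups.

\begin{prob}
Does Corollary~\ref{games} remain true for linear system games, or for quantum graph isomorphism?
\end{prob}

Isomorphism of finitely presented groups is $\Sigma^0_1$. We have treated homomorphisms between free hypergraph C*-algebras, but we leave their isomorphism problem open.

\begin{prob}
Is isomorphism of free hypergraph C*-algebras $\Sigma^1_1$-complete?
\end{prob}

\appendix
\section{Recurring runs and $\omega$-models}
\label{logic}

The following two facts are standard. The first is due to Harel, Pnueli and Stavi for Turing machines; see~\cite{harel}, and~\cite{ah} for counter machines.

\begin{lem}
The set of counter machines having a recurring run is $\Sigma^1_1$-hard.
\end{lem}

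\begin{proof}
Let $S\subseteq\N$ be $\Sigma^1_1$. By Kleene's normal form~\cite{sacks}, there is a uniformly computable sequence of trees $T_n\subseteq\N^{<\N}$ such that $n\in S$ if and only if $T_n$ has an infinite branch.

Counter machines compute all computable functions, so from $n$ we can build the following machine. It stores a code of a finite sequence, initially empty. It chooses a number by repeating an unmarked increment for as long as it likes, and appends this number to the sequence. It then tests whether the result is in $T_n$. If so, it takes a marked transition and chooses the next number. If not, it has no further transition. This machine has a recurring run exactly when $T_n$ has an infinite branch.
\end{proof}

\begin{lem}\label{omega}
Let $\Phi(n)$ be a formula such that ZFC proves $\{n:\Phi(n)\}$ to be $\Sigma^1_1$-hard. If ZFC has an $\omega$-model, then some instance $\Phi(n)$ is independent of $\mathrm{ZFC}+\mathrm{TA}$.
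\end{lem}

\begin{proof}
Let $\mathfrak M$ be an $\omega$-model of ZFC. It satisfies $\mathrm{TA}$, and its own set of true arithmetical sentences is $\mathrm{TA}$. Suppose that $\mathrm{ZFC}+\mathrm{TA}$ decides every $\Phi(n)$. A proof search with oracle $\mathrm{TA}$ then computes $\{n:\mathfrak M\models\Phi(n)\}$. The search runs in the same way inside $\mathfrak M$. So in $\mathfrak M$, a $\Sigma^1_1$-hard set is computable from $\mathrm{TA}$. But ZFC proves that every set computable from $\mathrm{TA}$ is $\Delta^1_1$, and that no $\Delta^1_1$ set is $\Sigma^1_1$-hard.
\end{proof}

\end{document}
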